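\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cnt}{\operatorname{count}}

\title{List Decoding from Insertions, Deletions and Substitutions:\\ The Exact Resilience Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every alphabet size $q$, \textbf{which combinations of adversarial insertions, deletions and substitutions can be list decoded at positive rate}. The answer was known for substitutions alone and, by a theorem of Guruswami, Haeupler and Shahrasbi, for insertions and deletions without substitutions. In the latter case the region is a polygon. With all three error types it is no longer a polytope. For binary codes and fractions $\gamma,\delta,\sigma$ of insertions, deletions and substitutions, its boundary is the plane $\gamma+2\delta+\frac94\sigma=1$ as long as $2\delta+3\sigma\le1$, and the quadric $4\gamma\sigma=(1-2\delta)(1-2\delta-2\sigma)$ beyond that.

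\smallskip

This is a special case of \textbf{a single-letter formula for the zero-rate list-decoding threshold of any weighted edit distance}. Costs may depend on the letters involved, the input and output alphabets may differ, and the adversary may have several budgets. The formula is the value of a game in which the code chooses letter frequencies and the adversary chooses a memoryless source and a stopping rule.

\smallskip

At distance $\eps$ below the threshold we give explicit positive-rate codes with polynomial-time decoding and list size $O(1/\eps^2)$, which is the best possible order in general. Above the threshold, a code with polynomial list size has only polynomially many codewords.
\end{abstract}

\section{Introduction}

The first question to ask about an error model is how much noise it takes to force the rate of every code to zero. For symbol substitutions the answer is classical. If the decoder may output a short list, as proposed by Elias~\cite{Elias}, then $q$-ary codes of positive rate can tolerate any fraction of substitutions below $1-1/q$, and none above it. For insertions and deletions, whose study goes back to Levenshtein~\cite{Lev}, the answer came only in 2020. Guruswami, Haeupler and Shahrasbi~\cite{GHS} showed that the tolerable pairs $(\gamma,\delta)$ of insertion and deletion fractions lie below the polygonal line through the points $\bigl(\frac{j(j-1)}{q},\frac{q-j}{q}\bigr)$ for $1\le j\le q$.

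\smallskip

Channels that lose synchronization, such as those arising in DNA storage, typically make all three kinds of errors. The usual remedy is to treat a substitution as a deletion followed by an insertion. This gives up a great deal of resilience. For binary codes it turns the theorem of~\cite{GHS} into the condition $\gamma+2\delta+3\sigma<1$, which allows only a $1/3$ fraction of substitutions when the truth is $1/2$. For large alphabets it allows $1-\Theta(1/\sqrt q)$ in place of $1-1/q$. To our knowledge, the true three-dimensional region was not known for any alphabet size.

\smallskip

This paper determines it for all of them. For $\delta,\sigma\ge0$ with $\delta+\sigma\le1$, put
\[
t=q(1-\delta-\sigma)\qquad\text{and}\qquad s=\min\{q\sigma,\,2-t\},
\]
and define the \emph{critical insertion fraction} $\gamma_q(\delta,\sigma)$ by
\begin{equation}\label{eq:gamma}
q\cdot\gamma_q(\delta,\sigma)=
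\begin{cases}
0 & \text{if } t\le 1,\\
(t-1)+(t-1)^2/s & \text{if } 1<t\le 1+s/2,\\
2(t-1)-s/4 & \text{if } 1+s/2<t<2,\\
\lfloor t\rfloor\,\bigl(2t-\lfloor t\rfloor-1\bigr) & \text{if } t\ge 2.
\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Fix $q\ge2$ and $\gamma,\delta,\sigma\ge0$ with $\delta+\sigma\le1$. Consider an adversary who applies up to $\gamma N$ insertions, $\delta N$ deletions and $\sigma N$ substitutions to a $q$-ary word of length $N$.
\begin{enumerate}
\item[(a)] If $\gamma<\gamma_q(\delta,\sigma)$, there is an explicit family of positive-rate codes that can be encoded and list decoded in polynomial time with constant list size.
\item[(b)] If $\gamma>\gamma_q(\delta,\sigma)$, every code that is list decodable with list size $L$ has at most $L\cdot N^{O(1)}$ codewords.
\end{enumerate}
\end{theorem}

Two features of this answer deserve mention. When $\delta+\sigma\le1-2/q$, the formula depends only on $\delta+\sigma$, so \textbf{a substitution is exactly as harmful as a deletion}. The extra insertion in the usual reduction is then unnecessary. At higher noise levels a substitution can be strictly worse than a deletion, and part of the boundary is curved. For $q=2$ and $\delta+\sigma<1/2$, the condition in part~(a) reads
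\[
\gamma+2\delta+\tfrac94\sigma<1\quad\text{if }2\delta+3\sigma\le1,
\qquad\quad
4\gamma\sigma<(1-2\delta)(1-2\delta-2\sigma)\quad\text{otherwise.}
\]

We derive Theorem~\ref{thm:main} from a result about arbitrary weighted edit distances. Let $\Sigma$ and $\Gamma$ be the input and output alphabets. Suppose that turning $i$ into $j$ costs $c(i,j)$, deleting $i$ costs $c(i,-)$, and inserting $j$ costs $c(-,j)$. For a distribution $y$ on $\Gamma$ define
\begin{equation}\label{eq:f}
f_i(y)=\min\left\{c(i,-),\ \min_{S\subseteq\Gamma,\ y(S)>0}\ \frac{\sum_{j\in S}y_j\,c(i,j)+\sum_{j\notin S}y_j\,c(-,j)}{y(S)}\right\},
\end{equation}
and let
\begin{equation}\label{eq:theta}
\Theta=\max_x\ \inf_y\ \sum_{i\in\Sigma}x_i\,f_i(y),
\end{equation}
where $x$ ranges over the distributions on $\Sigma$. We show that \textbf{$\Theta$ is the zero-rate list-decoding threshold}, measured in cost per symbol.

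To keep several budgets apart, we let costs be vectors in $\R_{\ge0}^d$ and allow the adversary a total cost of $BN$ in each coordinate, for a \emph{budget} $B\in\R^d_{\ge0}$. We assume that no insertion has the zero cost vector, so received words have length at most $KN$ for a constant $K=K(B)\ge1$. Every \emph{price vector} $\pi\in\R^d_{\ge0}$ turns the cost vectors into scalars, and we write $\Theta(\pi)$ for the resulting value of~\eqref{eq:theta}.

\begin{theorem}\label{thm:general}
Fix cost vectors and a budget $B$, all with rational entries.
\begin{enumerate}
\item[(a)] Suppose that $\pi\cdot B\le\Theta(\pi)-\eps$ for some $\eps>0$ and some price vector $\pi$, scaled so that no operation costs more than $1$. Then there is an explicit family of positive-rate codes that can be encoded, and list decoded against budget $B$, in polynomial time with list size at most $4|\Gamma|K^2/\eps^2$.
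\item[(b)] Suppose that $\pi\cdot B\ge\Theta(\pi)$ for every price vector $\pi$. Then for every $\eps>0$, a code that is list decodable against budget $B+(\eps,\dots,\eps)$ with list size $L$ has at most $L\cdot N^{O(1)}$ codewords.
\end{enumerate}
\end{theorem}

The order $1/\eps^2$ cannot be improved in this generality, because it is already necessary for substitutions alone~\cite{Blinovsky,GV}. Our codes have a very small constant rate, which we do not try to optimize. We make no claim about points on the boundary of the region.

\subsection{Overview and Intuition}

\subsubsection{The Attack: Making the Output Memoryless}

To defeat list decoding, the adversary must send many codewords to one received word. It can fix this word in advance by drawing its letters independently from a distribution $y$. It then processes the codeword from left to right. For an input letter $i$, it either deletes $i$ or reads output letters until it sees one that it is willing to align with $i$, paying for the rejected ones as insertions. This is an optimal stopping problem, and $f_i(y)$ is its value. Since the source has no memory, the expected cost depends only on the letter frequencies of the codeword.

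Without substitutions it suffices to take $y$ uniform on a subset of the alphabet. With substitutions, biased sources can do better. Take $q=2$ and $y=(2/3,1/3)$. The adversary lets every $0$ wait for the next $0$, and aligns every $1$ with whatever comes next. On a balanced codeword this costs $N/4$ insertions and $N/3$ substitutions. Time-sharing between the pure insertion attack and the pure substitution attack would need $N/3$ insertions for the same number of substitutions. Varying the bias traces out the curved part of the boundary.

\subsubsection{The Code: Making Every Output Look Memoryless}

A real adversary is not restricted to memoryless words. Suppose, however, that the codeword consists of long runs. A lower bound on the cost of aligning a run with a piece of the received word can be read off from the letter counts of that piece. We obtain such a bound from the dual of the stopping problem: if the piece has letter frequencies close to $y$, then a run of $i$'s pays almost $f_i(y)$ per letter.

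The adversary can therefore beat $\Theta$ only if the letter frequencies of the received word change at the scale of the runs. A word cannot have such changes at many scales at once, because their squares have a bounded sum. We give every symbol of a large outer alphabet its own scale, and we index the outer code so that two codewords rarely use the same scale at the same place, however they are aligned. Each codeword in the list then takes up its own $\Omega(\eps^2)$ share of the bounded sum.

\subsection{Organization of this Paper}

Section~\ref{sec:related} reviews earlier work and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:stopping} introduces the stopping problem and its dual. Section~\ref{sec:attack} proves part~(b) of Theorem~\ref{thm:general}, and Section~\ref{sec:codes} proves part~(a). Section~\ref{sec:region} evaluates the formula and proves Theorem~\ref{thm:main}.

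\subsection{Related Work}\label{sec:related}

Guruswami and Wang~\cite{GW} constructed positive-rate binary codes that are list decodable from any deletion fraction below $1/2$. Wachter-Zeh~\cite{WZ} and Hayashi and Yasunaga~\cite{HY} studied Johnson-type bounds for insertions and deletions. Haeupler, Shahrasbi and Sudan~\cite{HSS} used the synchronization strings of~\cite{HS} to obtain list-decodable codes of nearly optimal rate over large alphabets. Rates over fixed alphabets are studied in~\cite{HS20} and, recently, by Con, Doron and Ribeiro~\cite{CDR}.

The work closest to ours is~\cite{GHS}, which contains the case $\sigma=0$ of Theorem~\ref{thm:main} with a list size that grows very slowly with $N$. Our codes follow its architecture. The inner code consists of words that oscillate at widely separated scales, as in Bukh and Ma~\cite{BM} and Bukh and Zhou~\cite{BZ}. It is analyzed through the variance of local letter frequencies, decoded in sliding windows, and concatenated with the outer code of~\cite{HSS}. A related energy argument for words appears in~\cite{APP}. What is new here is the stopping formula with its matching attack and dual bound, the evaluation of the region, and the use of the variance argument on the entire received word, which gives the list size. For that last step we use the self-matching strings of~\cite{HS}.

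Unique decoding behaves quite differently. Bukh, Guruswami and H{\aa}stad~\cite{BGH} constructed positive-rate codes for every deletion fraction below $1-2/(q+\sqrt q)$. Guruswami, He and Li~\cite{GHL} proved that the unique-decoding threshold is strictly below the list-decoding threshold $1-1/q$, and Hamai~\cite{Hamai} recently showed that it equals $\sqrt2-1$ for $q=2$. We do not address unique decoding.

\section{Definitions and Preliminaries}\label{sec:prelim}

\subsection{Words and Weighted Edit Distance}

Throughout, $\Sigma$ and $\Gamma$ are finite and $q=|\Sigma|\ge2$. For a word $w$ and an interval $J$ of its positions, $w[J]$ is the corresponding factor. For $z\in\Gamma^*$, the vector $\cnt(z)\in\mathbb Z^\Gamma$ records how often each letter occurs. Inequalities between vectors hold coordinatewise.

\begin{definition}[Alignment]
An \emph{operation} is a pair $(i,j)$, $(i,-)$ or $(-,j)$ with $i\in\Sigma$ and $j\in\Gamma$. An \emph{alignment} of $u\in\Sigma^*$ with $w\in\Gamma^*$ is a sequence of operations whose first entries spell $u$ and whose second entries spell $w$, once the signs $-$ are dropped. Its cost is the sum of the costs of its operations.
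\end{definition}

We write $\mathbf c(o)\in\R^d_{\ge0}$ for the cost vector of an operation $o$. When a price vector $\pi$ is fixed, we write $c(o)=\pi\cdot\mathbf c(o)$, and $\cost(u,w)$ denotes the least scalar cost of an alignment of $u$ with $w$.

We often use the following observation. An alignment of a concatenation $u_1\cdots u_k$ with $w$ splits into alignments of $u_r$ with $w[J_r]$, where $J_1,\dots,J_k$ are consecutive, possibly empty, intervals that partition the positions of $w$.

\subsection{List-Decodable Codes}

A word $w$ is \emph{$B$-reachable} from $u\in\Sigma^N$ if some alignment of $u$ with $w$ has cost vector at most $BN$. In that case $|w|\le K(B)N$, where
\[
K(B)=1+\frac{\|B\|_1}{\min_j\|\mathbf c(-,j)\|_1}.
\]
A code $C\subseteq\Sigma^N$ is \emph{list decodable against budget $B$ with list size $L$} if every word is $B$-reachable from at most $L$ codewords. A list decoder must output at most $L$ messages, including those of all such codewords. An infinite family of codes has \emph{positive rate} if $\log|C|=\Omega(N)$. All parameters other than the block length are treated as constants.

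We use two published results. The first is a weak form of the main theorem of~\cite{HSS}.

\begin{theorem}[Haeupler, Shahrasbi and Sudan~\cite{HSS}]\label{thm:hss}
For all $0<\delta_0<1$ and $\gamma_0\ge0$ there is an explicit family of positive-rate codes over a constant-size alphabet with polynomial-time encoding and the following property. Given a word, one can list in polynomial time all messages whose codewords can be turned into that word by at most $\delta_0n$ deletions and $\gamma_0n$ insertions, where $n$ is the block length.
\end{theorem}

\begin{theorem}[Haeupler and Shahrasbi~{\cite[Section 6.2]{HS}}]\label{thm:hs}
For every $\eta>0$ and every $n$ one can construct in polynomial time a string $Z$ of length $n$, over an alphabet whose size depends only on $\eta$, that is \emph{$\eta$-self-matching}. This means that whenever $a_1<\dots<a_k$ and $b_1<\dots<b_k$ satisfy $Z[a_r]=Z[b_r]$ for all $r$, fewer than $\eta n$ indices $r$ have $a_r\ne b_r$.
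\end{theorem}

We also use the standard fact that for every $\eta>0$ and all large $n$ there are explicit positive-rate codes of length $n$ and relative Hamming distance at least $1-\eta$ over a constant-size alphabet, for instance concatenated codes~\cite{Forney}.

\section{The Stopping Problem}\label{sec:stopping}

\begin{definition}[Memoryless Strategy]
A \emph{strategy} consists of a distribution $y$ on $\Gamma$ and, for each $i\in\Sigma$, a set $S_i\subseteq\Gamma$ that is either empty or has $y(S_i)>0$. It processes an input letter $i$ using a stream of independent samples from $y$. If $S_i$ is empty, it deletes $i$. Otherwise it reads samples up to the first one in $S_i$, aligns that sample with $i$, and inserts the ones before it.
\end{definition}

If $S_i\neq\emptyset$, each letter $j$ is read $y_j/y(S_i)$ times in expectation. The expected cost vector of processing $i$ is therefore
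\[
\mathbf g_i=
\begin{cases}
\mathbf c(i,-)&\text{if }S_i=\emptyset,\\[1mm]
\dfrac{\sum_{j\in S_i}y_j\,\mathbf c(i,j)+\sum_{j\notin S_i}y_j\,\mathbf c(-,j)}{y(S_i)}&\text{otherwise.}
\end{cases}
\]
Thus $f_i(y)$ is the minimum of $\pi\cdot\mathbf g_i$ over the choice of $S_i$. For a distribution $x$ on $\Sigma$ we write
\begin{equation}\label{eq:thetax}
\Theta_x(\pi)=\inf_y\sum_ix_if_i(y)=\inf_{\text{strategies}}\ \pi\cdot\sum_ix_i\mathbf g_i .
\end{equation}
If all scalar costs are at most $1$, then $0\le f_i(y)\le c(i,-)\le1$. In that case $0\le\Theta_x\le1$ and $|\Theta_x-\Theta_{x'}|\le\|x-x'\|_1$. In particular, the maximum in~\eqref{eq:theta} is attained.

The next lemma says that on a single run, no alignment does better than a memoryless strategy with the same letter frequencies. It is the reason why our upper and lower bounds meet.

\begin{lemma}[Cost of a Run]\label{lem:run}
Suppose that all scalar costs lie in $[0,1]$. For every letter $i$, length $r\ge0$, word $z\in\Gamma^*$ and distribution $y$ on $\Gamma$,
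\[
\cost(i^r,z)\ \ge\ r\,f_i(y)-\bigl\|\cnt(z)-|z|\,y\bigr\|_1 .
\]
\end{lemma}

\begin{proof}
Write $f=f_i(y)$, and give each output letter $j$ the weight
\[
p_j=\min\{c(-,j),\ c(i,j)-f\}\in[-1,1].
\]
Deleting $i$ costs at least $f$, inserting $j$ costs at least $p_j$, and aligning $i$ with $j$ costs at least $f+p_j$. Summing over the operations of an alignment gives $\cost(i^r,z)\ge rf+p\cdot\cnt(z)$.

Since $\|p\|_\infty\le1$, it remains to show that $p\cdot y\ge0$. Let $S=\{j: c(i,j)-f<c(-,j)\}$. Then
\[
p\cdot y=\sum_{j\in S}y_j\,c(i,j)+\sum_{j\notin S}y_j\,c(-,j)-f\,y(S).
\]
If $y(S)=0$, this is nonnegative because the costs are. If $y(S)>0$, it is nonnegative by~\eqref{eq:f}.
\end{proof}

\section{Impossibility via Memoryless Strategies}\label{sec:attack}

A \emph{mixed strategy} is a finitely supported distribution over strategies. We write $\mathbf G_i$ for the expectation of $\mathbf g_i$ under it.

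\begin{lemma}\label{lem:attack}
Fix a mixed strategy, a vector $B\in\R^d_{\ge0}$ and $\xi>0$. Let $N$ be large, and let $C\subseteq\Sigma^N$ be such that $\sum_{r=1}^N\mathbf G_{u[r]}\le BN$ for all $u\in C$. Then some word is $(1+\xi)B$-reachable from at least $|C|/N^{O(1)}$ members of $C$.
\end{lemma}

\begin{proof}
Split the positions $1,\dots,N$ into $T$ segments of length at most $\lceil N/T\rceil$, where $T$ is a large constant. For each segment, independently, draw a strategy from the mixed strategy and then an infinite stream of samples from its distribution $y$. These choices do not depend on the codeword. Given $u\in C$, process each segment of $u$ letter by letter with the strategy and stream of that segment. This aligns $u$ with a concatenation of $T$ prefixes, one from each stream.

Let $X$ be the cost vector of this alignment. Its mean is $\sum_r\mathbf G_{u[r]}\le BN$. Conditioned on the strategies, the costs of the $N$ letters are independent. They have bounded variance, since each letter reads either no samples or a geometric number of them. The conditional mean of $X$ is a sum of $T$ independent terms of size $O(N/T)$. Hence each coordinate of $X$ has variance $O(N+N^2/T)$, with a constant that does not depend on $u$ or $T$.

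If $B_k=0$, then $X_k=0$ almost surely. If $B_k>0$, Chebyshev's inequality gives $\Pr[X_k>(1+\xi)B_kN]\le1/(2d)$ once $T$ and $N$ are large. So there is a choice of strategies and streams for which at least half of the words $u\in C$ have $X\le(1+\xi)BN$. For these words the output has length $O(N)$ and is determined by the $T$ prefix lengths. There are only $O(N^T)$ such outputs, and the most popular one proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(b)]
For a distribution $x$ on $\Sigma$, let $V_x$ be the set of vectors that are at least $\sum_ix_i\mathbf G_i$ for some mixed strategy. This set is convex and closed under increasing coordinates. If $B$ were outside its closure, a separating hyperplane would give a vector $\pi\ge0$ with $\pi\cdot B<\inf_{v\in V_x}\pi\cdot v$. By~\eqref{eq:thetax} the right side equals $\Theta_x(\pi)\le\Theta(\pi)$, contrary to the hypothesis.

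Let $B'=B+(\eps/2,\dots,\eps/2)$. We have shown that for every $x$ some mixed strategy has $\sum_ix_i\mathbf G_i<B'$ strictly in every coordinate. The same mixed strategy works in a neighborhood of $x$. By compactness, a fixed finite collection of mixed strategies covers all $x$.

Given a code, assign to each codeword a member of this collection that works for its letter frequencies. A constant fraction of the codewords receive the same one. Apply Lemma~\ref{lem:attack} to them, with $B'$ and with $\xi$ so small that $(1+\xi)B'\le B+(\eps,\dots,\eps)$. This gives $L\ge|C|/N^{O(1)}$.
\end{proof}

\section{Codes Approaching the Threshold}\label{sec:codes}

We now prove Theorem~\ref{thm:general}(a). Fix $\pi$ and $\eps$ as in its statement and write $\Theta=\Theta(\pi)$. All scalar costs lie in $[0,1]$, and $\eps\le\Theta\le1$. If $w$ is $B$-reachable from $u\in\Sigma^N$, then
\begin{equation}\label{eq:close}
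|w|\le KN\qquad\text{and}\qquad\cost(u,w)\le(\Theta-\eps)N .
\end{equation}

\subsection{Construction}

Set
\[
\Lambda=\Bigl\lceil\frac{8K}{\eps}\Bigr\rceil,\quad
R=\Bigl\lceil\frac{8(4q+\Lambda+2)}{\eps}\Bigr\rceil,\quad
L=\Bigl\lfloor\frac{4|\Gamma|K^2}{\eps^2}\Bigr\rfloor,\quad
\ell=\frac{16|\Gamma|(\Lambda+1)^2}{\eps^2},\quad
\eta=\frac{\eps}{32\Lambda L}.
\]
These constants are fixed before the outer alphabet is chosen.

\paragraph{Outer Code.}
Let $E_1$ be the encoder of a code of length $n$ from Theorem~\ref{thm:hss}, with $\delta_0=1-\eps/4$ and $\gamma_0=2\Lambda\ell$. Let $E_2$ be the encoder of a positive-rate code of length $n$ and relative Hamming distance at least $1-\eta/2$. Restrict both to a common set of $2^{\Omega(n)}$ messages. Let $Z$ be an $(\eta/2)$-self-matching string from Theorem~\ref{thm:hs}. The $r$-th symbol of the outer codeword of a message $\mu$ is the triple $(E_1(\mu)[r],E_2(\mu)[r],Z[r])$. We number the possible triples $1,\dots,M$, where $M$ does not depend on $n$.

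\begin{lemma}\label{lem:outer}
Every common subsequence of two distinct outer codewords has length at most $\eta n$.
\end{lemma}

\begin{proof}
By the choice of $Z$, at most $\eta n/2$ of its symbols sit at different positions in the two codewords. By the distance of $E_2$, at most $\eta n/2$ sit at the same position.
\end{proof}

\paragraph{Inner Code.}
Round a maximizer of~\eqref{eq:theta} to a distribution $x$ whose entries are multiples of $1/R$. This moves it by at most $q/R$ in the $\ell_1$ norm, so
\begin{equation}\label{eq:round}
\Theta_x\ge\Theta-\eps/8 .
\end{equation}
Let $m=R^{2M+1}$. For $a\in\{1,\dots,M\}$, the \emph{period} of $a$ is the word of length $R^{2a}$ that consists of one run of length $x_iR^{2a}$ for each letter $i\in\Sigma$, in a fixed order. The \emph{block} $U_a$ is this period repeated to total length $m$.

Our code is obtained by replacing each symbol $a$ of each outer codeword by $U_a$. It has block length $N=nm$. Since $m$ is a constant, it can be encoded in polynomial time and has $2^{\Omega(N)}$ messages. The encoding is injective if $x$ has at least two nonzero entries, because the blocks $U_a$ are then distinct. We may assume this: if the rounded $x$ is a point mass, move mass $1/R$ to a second letter. The total change is then at most $(q+2)/R\le\eps/8$, so~\eqref{eq:round} still holds.

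\subsection{Oscillations of the Received Word}

Fix a word $w\in\Gamma^*$. A \emph{cell of level $k$} is one of the consecutive intervals of length $R^k$ that partition its positions, where the last may be shorter. These partitions are nested. For a position $p$, let $Y_k(p)$ be the vector of letter frequencies in the level-$k$ cell containing $p$.

\begin{definition}[Oscillation]
The \emph{oscillation} of $w$ at position $p$ and symbol $a\in\{1,\dots,M\}$ is
\[
\Delta_a(p)=\|Y_{2a-1}(p)-Y_{2a+1}(p)\|_1\in[0,2].
\]
\end{definition}

\begin{lemma}\label{lem:energy}
For every word $w$ we have $\sum_{a=1}^M\sum_p\Delta_a(p)^2\le|\Gamma|\cdot|w|$.
\end{lemma}

\begin{proof}
Let $\mathcal E_k=\sum_p\|Y_k(p)\|_2^2$, which lies in $[0,|w|]$. On each cell of level $k+2$, the value of $Y_{k+2}$ is the average of $Y_k$. Hence $\sum_p\|Y_k(p)-Y_{k+2}(p)\|_2^2=\mathcal E_k-\mathcal E_{k+2}$. Sum this over $k=1,3,\dots,2M-1$ and use $\|v\|_1^2\le|\Gamma|\,\|v\|_2^2$.
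\end{proof}

Next we show that a block can be aligned cheaply only where the received word oscillates at the scale of that block.

\begin{lemma}[Cost of a Block]\label{lem:block}
For every word $w$, interval $J$ of its positions, and symbol $a$,
\[
\cost(U_a,w[J])\ \ge\ \Theta_x\,m-\sum_{p\in J}\Delta_a(p)-\frac{(4q+1)m+|J|}{R}.
\]
\end{lemma}

\begin{proof}
Let $P=R^{2a}$. Call cells of level $2a-1$ \emph{fine} and cells of level $2a+1$ \emph{coarse}. Split an optimal alignment along the $m/P$ periods of $U_a$.

Consider a period whose interval $I$ lies within one coarse cell, and let $y$ be the frequency vector of that cell. If $I$ is empty, take any $y$. Split the alignment further, so that the run of letter $i$ is aligned with an interval $I_i\subseteq I$. Every fine cell $F\subseteq I_i$ satisfies $\|\cnt(w[F])-|F|y\|_1=\sum_{p\in F}\Delta_a(p)$. At most $2P/R$ positions of $I_i$ lie outside such cells. Therefore
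\[
\bigl\|\cnt(w[I_i])-|I_i|\,y\bigr\|_1\le\sum_{p\in I_i}\Delta_a(p)+\frac{4P}{R}.
\]
We apply Lemma~\ref{lem:run} to all runs of the period, with the same $y$. Since $\sum_ix_if_i(y)\ge\Theta_x$, the period costs at least
\[
\Theta_xP-\sum_{p\in I}\Delta_a(p)-\frac{4qP}{R}.
\]

The interval of any other period crosses a boundary between coarse cells, and different periods cross different boundaries. So there are at most $|J|/(RP)+1$ such periods. We bound their cost from below by zero, which loses at most $P$ each and at most $|J|/R+P\le(|J|+m)/R$ in total. Summing over all periods proves the lemma.
\end{proof}

\subsection{List Size}

\begin{theorem}\label{thm:list}
For every word $w$, at most $L$ codewords $u$ satisfy~\eqref{eq:close}.
\end{theorem}

\begin{proof}
Suppose that distinct codewords $u_0,\dots,u_L$ satisfy~\eqref{eq:close}. For each of them, fix an optimal alignment with $w$ and split it along the $n$ blocks. Call a block \emph{short} if its interval has length at most $\Lambda m$. Each codeword has at most $KN/(\Lambda m)\le\eps n/8$ blocks that are not short.

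Let $A_k$ be the set of pairs $(p,a)$ such that $p$ lies in the interval of a short block of $u_k$ with outer symbol $a$. Note that $|A_k|\le|w|\le KN$. Summing Lemma~\ref{lem:block} over the short blocks of $u_k$ gives
\[
(\Theta-\eps)N\ \ge\ \Theta_xN-\frac{\eps N}{8}-\sum_{(p,a)\in A_k}\Delta_a(p)-\frac{(4q+1+K)N}{R}.
\]
By~\eqref{eq:round} and the choice of $R$, it follows that
\begin{equation}\label{eq:mass}
\sum_{(p,a)\in A_k}\Delta_a(p)\ge\frac{5\eps N}{8}.
\end{equation}

We claim that $|A_k\cap A_l|\le2\eta\Lambda N$ for $k\ne l$. Join a short block of $u_k$ to a short block of $u_l$ if they have the same outer symbol and their intervals share a position. Take a maximal matching in this bipartite graph. For each of its edges, choose a shared position. The blocks of the matching appear in the order of these positions in both codewords. So the matching is a common subsequence of the two outer codewords, and by Lemma~\ref{lem:outer} it has at most $\eta n$ edges. Every pair $(p,a)\in A_k\cap A_l$ gives an edge of the graph, and by maximality one of its endpoints is matched. There are at most $2\eta n$ matched blocks, and each accounts for at most $\Lambda m$ pairs. This proves the claim.

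Let $A'_k=A_k\setminus\bigcup_{l\ne k}A_l$. These sets are disjoint. Since $\Delta_a(p)\le2$, passing from $A_k$ to $A'_k$ reduces the sum in~\eqref{eq:mass} by at most $4L\eta\Lambda N=\eps N/8$. By the Cauchy--Schwarz inequality,
\[
\sum_{(p,a)\in A'_k}\Delta_a(p)^2\ \ge\ \frac{(\eps N/2)^2}{KN}=\frac{\eps^2N}{4K}.
\]
Summing over $k$ and applying Lemma~\ref{lem:energy} gives $L+1\le4|\Gamma|K^2/\eps^2$. This contradicts the definition of $L$.
\end{proof}

\subsection{Decoding}

Let $h=\lfloor\eps m/4\rfloor$, and note that $h\ge\eps m/8$. If $|w|>KN$, the decoder returns the empty list. Otherwise it proceeds as follows.

\begin{enumerate}
\item For each integer $k$ with $0\le k<|w|/h$, let the \emph{window} $w_k$ be the factor of $w$ that starts at position $kh+1$ and has length $(\Lambda+1)m$, truncated at the end of $w$.
\item Compute the set $\mathcal L_k$ of symbols $a$ such that $\cost(U_a,z)\le(\Theta-\eps/2)m$ for some factor $z$ of $w_k$. Windows have bounded length, so this is a table lookup.
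\item Write down the first components of the symbols in $\mathcal L_0$, then those in $\mathcal L_1$, and so on. Run the decoder of Theorem~\ref{thm:hss} on the resulting word $v$.
\item Output the messages found in Step~3 from whose codewords $w$ is $B$-reachable.
\end{enumerate}

\begin{lemma}\label{lem:window}
Every window satisfies $|\mathcal L_k|\le\ell$.
\end{lemma}

\begin{proof}
Regard $w_k$ as a word in its own right, with its own cells and oscillations. If $a\in\mathcal L_k$, then Lemma~\ref{lem:block} and~\eqref{eq:round} give
\[
\sum_p\Delta_a(p)\ \ge\ \frac{3\eps m}{8}-\frac{(4q+\Lambda+2)m}{R}\ \ge\ \frac{\eps m}{4}.
\]
Hence $\sum_p\Delta_a(p)^2\ge\eps^2m/(16(\Lambda+1))$. By Lemma~\ref{lem:energy}, these sums add up to at most $|\Gamma|(\Lambda+1)m$ over all $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(a)]
Let $w$ be $B$-reachable from the codeword $u$ of a message $\mu$, and split an optimal alignment along the blocks. Call a block \emph{good} if it is short and its alignment costs at most $(\Theta-\eps/2)m$. By~\eqref{eq:close}, the fraction of blocks that cost more is at most $(\Theta-\eps)/(\Theta-\eps/2)\le1-\eps/2$. So at least $\eps n/2-\eps n/8\geq\eps n/4$ blocks are good.

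The interval $J$ of a good block has $|J|>\eps m/4$. Otherwise all but at most $\eps m/4$ letters of the block would be deleted, at a cost of at least
\[
m\sum_ix_i\,c(i,-)-\frac{\eps m}{4}\ \ge\ \Bigl(\Theta_x-\frac\eps4\Bigr)m\ >\ \Bigl(\Theta-\frac\eps2\Bigr)m .
\]
If $J$ starts at position $p$, then it lies inside the window with index $k=\lfloor(p-1)/h\rfloor$, so the outer symbol of the block belongs to $\mathcal L_k$. The intervals of successive good blocks start more than $h$ positions apart, so their indices $k$ increase strictly. It follows that $E_1(\mu)$ and $v$ have a common subsequence of length at least $\eps n/4$.

There are at most $8Kn/\eps+1\le2\Lambda n$ windows, so $|v|\le2\Lambda\ell n=\gamma_0n$ by Lemma~\ref{lem:window}. Thus $v$ arises from $E_1(\mu)$ by at most $\delta_0n$ deletions and $\gamma_0n$ insertions, and Step~3 finds $\mu$.

Step~4 takes polynomial time. One runs the usual dynamic program for edit distance~\cite{WF} and stores, for each pair of prefixes, the set of all attainable cost vectors. There are only polynomially many of these, since there are only constantly many different operations. By Theorem~\ref{thm:list}, at most $L$ messages are output.
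\end{proof}

\section{The Region for Insertions, Deletions and Substitutions}\label{sec:region}

We now take $\Gamma=\Sigma$ and $d=3$. An insertion costs $(1,0,0)$, a deletion costs $(0,1,0)$, and $\mathbf c(i,j)$ is $(0,0,1)$ for $i\ne j$ and zero for $i=j$. Any sequence of edits induces an alignment that uses no more operations of each type. So the adversary of Theorem~\ref{thm:main} is the adversary with budget $B=(\gamma,\delta,\sigma)$.

For $1<t<2$ we use the abbreviations
\[
e=t-1\qquad\text{and}\qquad\theta=\min\{e/s,\,1/2\},
\]
with $\theta=1/2$ if $s=0$. Then $s=\min\{q\sigma,1-e\}$, and the two middle cases of~\eqref{eq:gamma} can be written together in either of the forms
\begin{equation}\label{eq:middle}
q\,\gamma_q(\delta,\sigma)=(1+2\theta)e-\theta^2s=2e-\theta s+\theta^2s .
\end{equation}
The function $\gamma_q$ is continuous. Indeed, the two middle cases agree when $e=s/2$, their value lies between $e$ and $2e$ and so tends to $0$ as $t\to1$, and it tends to $2$ as $t\to2$.

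\subsection{Supporting Planes}

\begin{lemma}\label{lem:prices}
For $0\le\alpha\le\beta$, the price vector $\pi=(1,\alpha,\beta)$ satisfies
\[
q\,\Theta(\pi)\ \ge\ \min\Bigl\{\min_{1\le k\le q}H_k,\ \ 2\sqrt\beta-1+\alpha(q-2)\Bigr\},
\qquad\text{where }H_k=k(k-1)+\alpha(q-k).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:three}
f_i(y)\ge\min\{\alpha,\ \beta(1-y_i),\ 1/y_i-1\},
\end{equation}
where $1/0=\infty$. Deleting $i$ costs $\alpha$. Consider a set $S$ with $\rho=y(S)>0$. If $\rho\le y_i$, the insertions alone cost $(1-\rho)/\rho\ge1/y_i-1$. If $\rho>y_i$, the cost is at least
\[
\frac{\beta(\rho-y_i)+1-\rho}{\rho}=\beta-1+\frac{1-\beta y_i}{\rho}.
\]
This expression is monotone in $\rho$. It equals $1/y_i-1$ at $\rho=y_i$ and $\beta(1-y_i)$ at $\rho=1$, which proves~\eqref{eq:three}.

Taking $x$ uniform in~\eqref{eq:theta}, it suffices to bound $\sum_if_i(y)$ for every $y$. For each letter, choose a term that attains the minimum in~\eqref{eq:three}. Suppose that $k$ letters choose the third term, and that $l$ letters of total mass $z$ choose the second.

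If $k=0$, the sum is at least $\beta(l-z)+\alpha(q-l)\ge\alpha(q-z)\ge H_1$. So let $k\ge1$, which implies $z<1$. By convexity, the $k$ letters contribute at least $k^2/(1-z)-k$. If $l=0$, the sum is at least $H_k$. If $l\ge1$, then $k<q$, and since $\beta\ge\alpha$ the sum is at least
\[
\frac{k^2}{1-z}-k+\beta(1-z)+\alpha(q-k-1).
\]
For $k=1$ this is at least $2\sqrt\beta-1+\alpha(q-2)$, by the inequality of arithmetic and geometric means. For $k\ge2$ we have $k^2/(1-z)\ge k^2+2kz$, so it is at least $(1-z)H_k+zH_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
It suffices to find a price vector with $\pi\cdot B<\Theta(\pi)$. We can then round $B$ up to a rational vector that satisfies the same inequality, rescale $\pi$, and apply Theorem~\ref{thm:general}(a). Since $\gamma_q(\delta,\sigma)>0$, we have $t>1$. In each case below we use $q(\delta+\sigma)=q-t$ and $H_{k+1}-H_k=2k-\alpha$.

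\emph{Case 1: $t\ge2$.} Let $j=\lfloor t\rfloor$ and $\alpha=\beta=2j$. Then $\min_kH_k=H_j=j(2q-j-1)$. The other term in Lemma~\ref{lem:prices} is at least $H_2$, because $2\sqrt\beta-1\ge3$. Hence
\[
q\,\pi\cdot B=q\gamma+2j(q-t)<j(2t-j-1)+2j(q-t)=H_j\le q\,\Theta(\pi).
\]

\emph{Case 2: $1<t<2$ and $s=q\sigma$.} Let $\alpha=1+2\theta$ and $\beta=(1+\theta)^2$. Since $\alpha\le2$, both terms in Lemma~\ref{lem:prices} equal $\alpha(q-1)$. By~\eqref{eq:middle},
\[
q\,\pi\cdot B=q\gamma+\alpha(q-1-e)+\theta^2s<\alpha(q-1)\le q\,\Theta(\pi).
\]

\emph{Case 3: $1<t<2$ and $s=1-e$.} Let $\alpha=\beta=(1+\theta)^2$. The second term in Lemma~\ref{lem:prices} is $1+2\theta+\alpha(q-2)=\alpha(q-1)-\theta^2$. It is at most $H_1$, and it is at most $H_2$ because $\theta\le1/2$. The sequence $H_k$ increases from $k=2$ on, because $\alpha\le9/4$. By~\eqref{eq:middle},
\[
q\,\pi\cdot B<(1+2\theta)e-\theta^2(1-e)+\alpha(q-1-e)=\alpha(q-1)-\theta^2\le q\,\Theta(\pi).\qedhere
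\]
\end{proof}

\subsection{Matching Strategies}

\begin{lemma}\label{lem:match}
For all $\delta,\sigma\ge0$ with $\delta+\sigma\le1$, some mixed strategy has $\mathbf G_i\le(\gamma_q(\delta,\sigma),\delta,\sigma)$ for every letter $i$.
\end{lemma}

\begin{proof}
We relabel the alphabet by a uniformly random permutation. This makes $\mathbf G_i$ the same for all $i$, namely $1/q$ times the sum of the expected costs of all $q$ letters. The counts below refer to this sum.

A letter $i$ with $y_i=0$ can either be deleted, by taking $S_i=\emptyset$, or substituted, by taking $S_i=\Sigma$. Call such a letter \emph{discarded}. By mixing, the discarded letters can be divided between deletions and substitutions in any proportion. We use two kinds of strategies.
\begin{itemize}
\item $\mathsf A_j$, for $1\le j\le q$. The distribution $y$ is uniform on $j$ letters, each with $S_i=\{i\}$. This makes $j(j-1)$ insertions and discards $q-j$ letters.
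\item $\mathsf B_\theta$. We take $y_1=1/(1+\theta)$ and $y_2=\theta/(1+\theta)$, with $S_1=\{1\}$ and $S_2=\Sigma$. This makes $\theta$ insertions and $1/(1+\theta)$ substitutions, and discards $q-2$ letters.
\end{itemize}

If $t\le1$, use $\mathsf A_1$. It makes no insertions and discards $q-1\le q(\delta+\sigma)$ letters.

If $t\ge2$, let $j=\lfloor t\rfloor$. Use $\mathsf A_{j+1}$ with probability $t-j$ and $\mathsf A_j$ otherwise. This discards $q-t=q(\delta+\sigma)$ letters and makes $j(j-1)+2j(t-j)=j(2t-j-1)$ insertions.

If $1<t<2$, use $\mathsf B_\theta$, $\mathsf A_2$ and $\mathsf A_1$ with probabilities
\[
s(1+\theta),\qquad e-\theta s,\qquad 1-e-s,
\]
respectively. These are nonnegative and sum to $1$. The number of insertions is $\theta s(1+\theta)+2(e-\theta s)$, which equals $q\gamma_q(\delta,\sigma)$ by~\eqref{eq:middle}. The letters that are not discarded undergo $s\le q\sigma$ substitutions. The number of discarded letters is $q-2+(1-e-s)=q(\delta+\sigma)-s$. We divide them into $q\delta$ deletions and $q\sigma-s$ substitutions.
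\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Since $\gamma>\gamma_q(\delta,\sigma)$ and $\gamma_q$ is continuous, there is a $\lambda\in(0,1)$ with $\lambda\gamma\ge\gamma_q(\lambda\delta,\lambda\sigma)$. By Lemma~\ref{lem:match}, some mixed strategy has $\mathbf G_i\le\lambda B$ for all $i$. Apply Lemma~\ref{lem:attack} to the whole code $C$, with the vector $\lambda B$ and with $1+\xi=1/\lambda$. It gives a word that is $B$-reachable from at least $|C|/N^{O(1)}$ codewords. Hence $|C|\le L\cdot N^{O(1)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APP} M.~Axenovich, Y.~Person and S.~Puzynina. A regularity lemma and twins in words. \emph{J. Combin. Theory Ser. A} 120 (2013), 733--743.

\bibitem{Blinovsky} V.~M. Blinovsky. Bounds for codes in the case of list decoding of finite volume. \emph{Problems of Information Transmission} 22 (1986).

\bibitem{BGH} B.~Bukh, V.~Guruswami and J.~H{\aa}stad. An improved bound on the fraction of correctable deletions. \emph{IEEE Trans. Inform. Theory} 63 (2017), 93--103.

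\bibitem{BM} B.~Bukh and J.~Ma. Longest common subsequences in sets of words. \emph{SIAM J. Discrete Math.} 28 (2014), 2042--2049.

\bibitem{BZ} B.~Bukh and L.~Zhou. Twins in words and long common subsequences in permutations. \emph{Israel J. Math.} 213 (2016), 183--209.

\bibitem{CDR} R.~Con, D.~Doron and J.~Ribeiro. The insertion list-decoding capacity and an improved bound on the deletion list-decoding capacity. arXiv:2607.03989, 2026.

\bibitem{Elias} P.~Elias. List decoding for noisy channels. Technical Report 335, Research Laboratory of Electronics, MIT, 1957.

\bibitem{Forney} G.~D. Forney. \emph{Concatenated Codes}. MIT Press, 1966.

\bibitem{GHS} V.~Guruswami, B.~Haeupler and A.~Shahrasbi. Optimally resilient codes for list-decoding from insertions and deletions. In \emph{STOC}, 2020. arXiv:1909.10683.

\bibitem{GHL} V.~Guruswami, X.~He and R.~Li. The zero-rate threshold for adversarial bit-deletions is less than $1/2$. \emph{IEEE Trans. Inform. Theory} 69 (2023), 2218--2239.

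\bibitem{GV} V.~Guruswami and S.~Vadhan. A lower bound on list size for list decoding. \emph{IEEE Trans. Inform. Theory} 56 (2010).

\bibitem{GW} V.~Guruswami and C.~Wang. Deletion codes in the high-noise and high-rate regimes. \emph{IEEE Trans. Inform. Theory} 63 (2017). arXiv:1411.6667.

\bibitem{HS} B.~Haeupler and A.~Shahrasbi. Synchronization strings: codes for insertions and deletions approaching the Singleton bound. In \emph{STOC}, 2017. arXiv:1704.00807.

\bibitem{HS20} B.~Haeupler and A.~Shahrasbi. Rate-distance trade-offs for list-decodable insertion-deletion codes. arXiv:2009.13307, 2020.

\bibitem{HSS} B.~Haeupler, A.~Shahrasbi and M.~Sudan. Synchronization strings: list decoding for insertions and deletions. In \emph{ICALP}, 2018. arXiv:1802.08663.

\bibitem{Hamai} R.~Hamai. The zero-rate threshold for adversarial binary deletions. arXiv:2612.22047, 2026.

\bibitem{HY} T.~Hayashi and K.~Yasunaga. On the list decodability of insertions and deletions. \emph{IEEE Trans. Inform. Theory} 66 (2020).

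\bibitem{Lev} V.~I. Levenshtein. Binary codes capable of correcting deletions, insertions, and reversals. \emph{Soviet Physics Doklady} 10 (1966), 707--710.

\bibitem{WZ} A.~Wachter-Zeh. List decoding of insertions and deletions. \emph{IEEE Trans. Inform. Theory} 64 (2018).

\bibitem{WF} R.~A. Wagner and M.~J. Fischer. The string-to-string correction problem. \emph{J. ACM} 21 (1974), 168--173.

\end{thebibliography}

\end{document}
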